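\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On finite bases of identities of matrix algebras and finite-dimensional algebras in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A$ be an associative algebra of dimension $d$ over a field $K$. We prove that the identities of $A$ have a finite basis whenever the characteristic of $K$ exceeds a bound depending only on $d$. In particular, for every $n$ the matrix algebra $M_n(K)$ is finitely based in all but finitely many characteristics. For infinite $K$ of large characteristic, a basis is obtained by reducing a basis of identities of $M_n(\QQ)$. This answers Procesi's question on generic matrices modulo $p$ affirmatively for every $n$ and almost all $p$.
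\end{abstract}

\section{Introduction}

Let $K$ be a field and $K\la X\ra$ the free associative algebra without $1$ on an infinite set $X=\{x_1,x_2,\dots\}$. The polynomials that vanish identically on a $K$-algebra $A$ form a {\it $T$-ideal} $\Id(A)$, that is, an ideal stable under all substitutions of polynomials for the variables. A {\it basis of identities} of $A$ is a set generating $\Id(A)$ as a $T$-ideal. All algebras below are associative, and they need not have a unit. Our main result is

\begin{theorem}\label{main}
For every $d$ there are positive integers $N$ and $D$ with the following property. If $K$ is an infinite field in which $N\ne0$, and $A$ is a $K$-algebra of dimension $d$, then the multilinear identities of $A$ of degree at most $D$ generate the $T$-ideal $\Id(A)$. In particular, $A$ has a finite basis of identities.
\end{theorem}

Finite-dimensional algebras over finite fields are finitely based by the theorem of Kruse \cite{Kr} and L'vov \cite{Lv}. Hence, {\it for every $n$, the algebra $M_n(K)$ has a finite basis of identities over every field $K$ of sufficiently large characteristic}. Nothing changes if one works with unital algebras, since allowing the substitution of $1$ only adds consequences.

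In characteristic zero every $T$-ideal is finitely generated, by Kemer's solution of the Specht problem \cite{Ke1}. This fails in every positive characteristic, as was shown by Belov, Grishin and Shchigolev \cite{Be2,Gr,Sh}. The ascending chain condition survives in a fixed finite number of variables \cite{Ke2,Be3}, but that does not yield a finite basis even for $M_n(K)$. Koshlukov \cite{Ko} found a finite basis for $M_2(K)$ over infinite fields of odd characteristic. As far as we know, the answer was not known for any $n\ge3$ over any infinite field of positive characteristic. The problem for finite-dimensional algebras is discussed in \cite{BMD,Dr}.

Our starting point was Olshanskii's paper \cite{O}, which reduces inclusions between products of $T$-ideals, over any field, to inclusions between factors. The most important factors are the ideals $\Id(M_n(K))$, and one would like to know how they depend on $K$. For a ring $A$ put $A_K=K\otimes A$.

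\begin{theorem}\label{red}
Let $A$ be a ring whose additive group is free of finite rank, for example $A=M_n(\ZZ)$. Let $f_1,\dots,f_m\in\ZZ\la X\ra$ be a multilinear basis of identities of $A_\QQ$. There is a positive integer $N$ such that, for every infinite field $K$ in which $N\neq 0$,
\begin{enumerate}
\item[(a)] $f_1,\dots,f_m$ is a basis of identities of $A_K$;
\item[(b)] each multihomogeneous component of $K\la X\ra/\Id(A_K)$ has the same dimension as the corresponding component of $\QQ\la X\ra/\Id(A_\QQ)$.
\end{enumerate}
\end{theorem}

Thus the codimensions and Hilbert series of $M_n(K)$ in large characteristic are those of characteristic zero. Procesi \cite{P1} asked whether the algebra of generic $n\times n$ matrices over $\ZZ/p\ZZ$ is $R/pR$, where $R$ is the ring of generic matrices over $\ZZ$. This is false for $n=p=2$ \cite{Sc,ADKT}, and Kemer and Averyanov \cite{KA} proved it for two generic $3\times3$ matrices when $p>3$. By (b), it is true for every $n$ and any number of matrices, once $p$ is large in terms of $n$ alone. We also obtain

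\begin{corollary}\label{tors}
Let $I$ be a $T$-ideal of $\ZZ\la X\ra$ such that $\QQ I$ contains the Capelli identities of some order $c$, that is, all multilinear polynomials alternating in $c$ variables. Then the additive group of $\ZZ\la X\ra/I$ has $p$-torsion for only finitely many primes $p$.
\end{corollary}

For polynomials of one fixed degree, Theorem \ref{red} is a matter of linear algebra. The point is that one $N$ serves all degrees and all numbers of variables, including degrees far above the characteristic. This is false for rings of infinite rank. The Grassmann algebra without $1$ has the basis $[[x,y],z]$ in characteristic zero, but it satisfies $x^p=0$ in every odd characteristic $p$.

The proof starts from a filtration of the relatively free algebra in characteristic zero whose layers are finite modules over rings of traces. Such filtrations come from Kemer's theory and were used by Belov \cite{Be1} and Procesi \cite{P2}. To each layer we attach a three-term complex whose homology controls the identities that do not follow from identities of lower degree. Traces of words of length at least two annihilate this homology, so in a fixed number of variables it vanishes in high degrees. We then pass to arbitrarily many variables, over a finitely generated ring of coefficients, by means of a theorem of Franjou and van der Kallen \cite{FK}. The idea of extending Weyl's polarization theorem to large characteristic through good filtrations appears, for rings of invariants, in the work of Derksen and Makam \cite{DM}.

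\section{Finite-dimensional algebras in a variety}

Throughout the paper $\Omega$ is an algebraically closed field of characteristic zero. In this section $A$ and $B$ are finite-dimensional $\Omega$-algebras with $\Id(A)\subseteq\Id(B)$. We show that this inclusion is witnessed by finitely many scalars, which can later be reduced modulo primes.

Let $A^+$ be $A$ with a unit adjoined. Every $a\in A$ has {\it spectral idempotents} $p_\nu\in A^+$, $\nu\in\Omega$. These are pairwise orthogonal polynomials in $a$ with sum $1$ such that $(a-\nu)p_\nu$ is nilpotent. For $\nu\ne0$ the polynomial $p_\nu$ has no constant term.

Fix a finite set of {\it labels}, one of which is $0$. A {\it frame} in $A$ is a family of pairwise orthogonal, possibly zero, idempotents $\eps_\lambda\in A^+$, one for each label, with $\eps_\lambda\in A$ for $\lambda\ne0$. Suppose that each variable $y_k$ is given a {\it type} $(\alpha_k,\beta_k)$, which is a pair of labels. A polynomial $f(y_1,\dots,y_r)$ is a {\it typed identity} of $A$ if, for every frame, it vanishes whenever $y_k\in\eps_{\alpha_k}A\eps_{\beta_k}$ for all $k$. The proof of the next lemma imitates Formanek's construction of central polynomials \cite{Fo}.

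\begin{lemma}\label{typed}
Every typed identity of $A$ is a typed identity of $B$.
\end{lemma}

\begin{proof}
We may assume that the typed identity $f$ is multilinear, letting the new variables in a linearization inherit their types. Write $(\lambda_1,\dots,\lambda_{2r})=(\alpha_1,\beta_1,\dots,\alpha_r,\beta_r)$ and consider the commutative polynomial
$$\Delta(t_1,\dots,t_{2r})=\prod_{u<v,\ \lambda_u\ne\lambda_v}(t_u-t_v)\prod_{\lambda_u\ne0}t_u .$$
Take $q>(\dim A)^r$, expand $\Delta^q=\sum c_m t_1^{m_1}\cdots t_{2r}^{m_{2r}}$, and put
$$g(x,y_1,\dots,y_r)=\sum c_m\, f(x^{m_1}y_1x^{m_2},\dots,x^{m_{2r-1}}y_rx^{m_{2r}}).$$

We claim that $g\in\Id(A)$. Fix $x\in A$, and let $t_{2k-1}$ and $t_{2k}$ act on $A^{\otimes r}$ by left and right multiplication by $x$ in the $k$th factor. As a linear map $A^{\otimes r}\to A$, the polynomial $g$ equals $f\circ\Delta^q$. The space $A^{\otimes r}$ is the direct sum of the invariant subspaces $\bigotimes_k p_{\nu_{2k-1}}Ap_{\nu_{2k}}$, where the $p_\nu$ are the spectral idempotents of $x$. If $\Delta(\nu_1,\dots,\nu_{2r})=0$, then $\Delta$ is nilpotent on this subspace, and $\Delta^q$ annihilates it. Otherwise let $\eps_\lambda$ be the sum of the distinct $p_{\nu_u}$ with $\lambda_u=\lambda$. These idempotents form a frame, and so $f$ vanishes on the subspace. This proves the claim.

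It follows that $g\in\Id(B)$. Given a frame in $B$, choose distinct scalars $\kappa_\lambda$ with $\kappa_0=0$ and put $x=\sum\kappa_\lambda\eps_\lambda\in B$. For $y_k\in\eps_{\alpha_k}B\eps_{\beta_k}$ we obtain
$0=g=\Delta(\kappa_{\lambda_1},\dots,\kappa_{\lambda_{2r}})^qf(y_1,\dots,y_r)$, and the scalar factor is not zero.
\end{proof}

\begin{lemma}\label{section}
The algebra $B$ is a homomorphic image of a subalgebra of $A\otimes C$ for some finite-dimensional commutative $\Omega$-algebra $C$.
\end{lemma}

\begin{proof}
Write $B=S\oplus J$, where $S=\bigoplus_{i\ge1}M_{n_i}(\Omega)$ is a subalgebra, $J$ is the radical and $J^{s+1}=0$. Let $P$ be the free product of $S$ and $\Omega\la X\ra$ as algebras without $1$, graded by the degree in $X$. Let $H$ be the intersection of the kernels of all homomorphisms $P\to A$. This ideal is multihomogeneous and stable under substitutions for the variables. We first prove that every homomorphism $\psi\colon P\to B$ annihilates $H$.

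It suffices to treat multilinear elements $g(x_1,\dots,x_r)\in H$ with $r\ge1$. Indeed, an element $g$ of degree zero is recovered from $gx_1$ by substituting the unit $1_S$ of $S$ for $x_1$. Let $e^i_{ab}$ be the matrix units of $S$. Put $n_0=1$, $e^0_{11}=1-1_S\in S^+$ and $e_i=e^i_{11}$. Since $1=\sum_{i,a}e^i_{a1}e^i_{1a}$, the element $g$ is a sum of two-sided multiples of substitution instances of elements
$$h=e^i_{1a}\;g(e^{\alpha_1}_{a_11}x_1e^{\beta_1}_{1b_1},\dots,e^{\alpha_r}_{a_r1}x_re^{\beta_r}_{1b_r})\;e^j_{b1}\in H .$$
The space $e_iS^+e_j$ is $\Omega e_i$ for $i=j$ and zero otherwise. Therefore
$h=f(e_{\alpha_1}x_1e_{\beta_1},\dots,e_{\alpha_r}x_re_{\beta_r})$ for an ordinary multilinear polynomial $f$. We must show that $\psi(h)=0$ for every $\psi$.

Take as labels $0$ and the pairs $(i,a)$ with $i\ge1$ and $a$ a residue modulo $n_i$. Identify $i$ with $(i,1)$. Introduce variables $y_k$ of type $(\alpha_k,\beta_k)$ and $u_{ia}$ of type $((i,a),(i,a+1))$. Put $w_i=u_{i1}\cdots u_{in_i}$ and $w_0=1$. We claim that for $q>\dim A$
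$$\tilde f=f(w_{\alpha_1}^q\,y_1\,w_{\beta_1}^q,\dots,w_{\alpha_r}^q\,y_r\,w_{\beta_r}^q)$$
is a typed identity of $A$.

Fix a frame in $A$ and values of the variables of the prescribed types. For $i\geq1$ let $\eta_i$ be the sum of the spectral idempotents $p_\nu$ of $w_i$ with $\nu\ne0$. Then $w_i^q=\eta_iw_i^q$, and there is a polynomial $v_i$ in $w_i$, without constant term, such that $w_iv_i=\eta_i$. The elements
$$\rho_{ia}=\eta_iu_{i1}\cdots u_{i,a-1},\qquad \sigma_{ia}=u_{ia}\cdots u_{in_i}v_i\qquad(1\le a\le n_i)$$
satisfy $\rho_{ia}\sigma_{jb}=\delta_{ij}\delta_{ab}\eta_i$. Hence $\varphi(e^i_{ab})=\sigma_{ia}\rho_{ib}$ defines a homomorphism $\varphi\colon S\to A$ with $\varphi(e_i)=\eta_i$. The idempotent $\eps_0$ is orthogonal to $\varphi(1_S)$, so $\varphi(e_0)=1-\varphi(1_S)$ acts on $\eps_0$ as the identity from both sides. Extend $\varphi$ to $P$ by sending $x_k$ to $w_{\alpha_k}^qy_kw_{\beta_k}^q$. This element is then also the image of $e_{\alpha_k}x_ke_{\beta_k}$. So the value of $\tilde f$ is $\varphi(h)=0$, as claimed.

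By Lemma \ref{typed}, $\tilde f$ is a typed identity of $B$. Use the frame formed by the $\psi(e^i_{aa})$, $i\ge 0$, and the values $u_{ia}=\psi(e^i_{a,a+1})$, $y_k=\psi(e_{\alpha_k}x_ke_{\beta_k})$. This gives $\psi(h)=0$. Thus $\psi(H)=0$.

Now let $P'\subseteq P$ be generated by $S$ and $\dim J$ variables. Let $\psi\colon P'\to B$ be the surjection that is the identity on $S$ and maps the variables to a basis of $J$. The homogeneous components of $P'$ are finite-dimensional. So there are homomorphisms $\varphi_1,\dots,\varphi_l\colon P'\to A$ such that every element of degree at most $s$ annihilated by all of them lies in $H$. Put $C=(\Omega[t]/(t^{s+1}))^l$. Define $\Phi\colon P'\to A\otimes C$ by requiring its $j$th component to agree with $\varphi_j$ on $S$ and to send $x_k$ to $t\varphi_j(x_k)$. If $\Phi(g)=0$, then the homogeneous components of $g$ of degree at most $s$ lie in $H$, and $\psi$ maps the other components into $J^{s+1}=0$. Hence $\psi$ factors through $\Phi(P')$.
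\end{proof}

\section{Trace layers and substitution complexes}

Let $\Lambda$ be a commutative ring and $B$ a $\Lambda$-algebra with a finite basis $(b_j)$. The letter $V$ always denotes a free $\Lambda$-module of finite rank, whose basis elements we regard as variables. We write $\Lambda\la V\ra=\bigoplus_{m\ge1}V^{\otimes m}$. For a $T$-ideal $I$, the set of its elements in these variables is $I(V)$. Put
$$\cO(V)=\Sym(B^*\otimes V),\qquad E(V)=B\otimes\cO(V).$$
The {\it generic evaluation} $\gamma\colon\Lambda\la V\ra\to E(V)$ is the homomorphism sending $x\in V$ to $\sum_j b_j\otimes(b_j^*\otimes x)$. If $\Lambda$ is an infinite field, its kernel is $\Id(B)(V)$. A homomorphism $\Lambda\la V\ra\to\Lambda\la V'\ra$ induces a unique homomorphism $\cO(V)\to\cO(V')$ for which the resulting map $E(V)\to E(V')$ commutes with $\gamma$. In this way substitutions act on $E$.

For the rest of this paragraph the base is a field $F$ of characteristic zero. Let $J$ be the radical of $B$. Put $t(B)=\dim B/J$, and let $s(B)$ be the least $s\ge0$ with $J^{s+1}=0$. Let $\tau(a)$ be the trace of left multiplication by $a\in B$ on $B/J$. Extend $\tau$ to an $\cO(V)$-linear map $E(V)\to\cO(V)$, and abbreviate $\tau(\gamma(w))$ to $\tau(w)$. We call $(I,I',B)$ a {\it trace layer} if $I\subseteq I'$ are $T$-ideals of $F\la X\ra$, $I'\cap\Id(B)=I$, and for every $V$ the space
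$$L(V)=\gamma(I'(V))\cong I'(V)/I(V)$$
is closed under multiplication by all $\tau(w)$, $w\in F\la V\ra$.

We use three theorems of Kemer \cite{Ke1}. Detailed proofs are in \cite{AGPR}; for (K2) and (K3) see also \cite{AKK,P2}.
\begin{enumerate}
\item[(K1)] The $T$-ideals of $\Omega\la X\ra$ satisfy the ascending chain condition.
\item[(K2)] A $T$-ideal of $\Omega\la X\ra$ contains the Capelli identities of some order if and only if it equals $\Id(B)$ for a finite-dimensional $\Omega$-algebra $B$.
\item[(K3)] If $B\ne0$ is finite-dimensional, then $\Id(B)=\bigcap_{j=1}^l\Id(B_j)$ for finite-dimensional algebras $B_j$ with the following property. For every $\mu$ there is a multilinear polynomial outside $\Id(B_j)$ that alternates in each of $\mu$ sets of $t(B_j)$ variables and in each of $s(B_j)$ sets of $t(B_j)+1$ variables, all these sets being disjoint.
\end{enumerate}

The next two lemmas are versions of known facts \cite{Be1,P2}. We prove them in the form that we need.

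\begin{lemma}\label{filt}
For a finite-dimensional $\Omega$-algebra $A$ there are $T$-ideals $\Id(A)=I_0\subset I_1\subset\dots\subset I_r=\Omega\la X\ra$ and finite-dimensional algebras $B_i$ such that $\Id(A)\subseteq\Id(B_i)$ and each $(I_{i-1},I_i,B_i)$ is a trace layer.
\end{lemma}

\begin{proof}
By (K1), it suffices to extend a proper $T$-ideal $I\supseteq\Id(A)$ to a trace layer $(I,I',B)$ with $I'\neq I$. Write $I=\bigcap\Id(B_j)$ using (K2) and (K3). Let $(t,s)$ be the lexicographically largest of the pairs $(t(B_j),s(B_j))$, and take $\mu$ greater than all $s(B_j)$. Consider the multilinear polynomials $f$ alternating in $\mu$ disjoint sets of $t$ variables and in $s$ further disjoint sets of $t+1$ variables. Their substitution instances span a $T$-ideal $W$, and $W\not\subseteq I$ by (K3).

Evaluate such an $f$ on elements of a basis of $B_j$ that contains a basis of the radical $J_j$. In a non-zero value, every alternating set with more than $t(B_j)$ variables receives a radical element. Hence $f\in\Id(B_j)$ if $(t(B_j),s(B_j))<(t,s)$. Otherwise let $x_1,\dots,x_t$ be one of the small sets, and fix values of the other variables. The large sets already supply $s$ radical factors, so $f$ vanishes if some $x_i$ lies in $J_j$. Thus $f$ factors through the top exterior power of $B_j/J_j$, and we get the Razmyslov--Zubrilin relation
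$$\sum_{i=1}^t f(x_1,\dots,wx_i,\dots,x_t,\dots)=\tau_j(w)\,f(x_1,\dots,x_t,\dots)\quad\hbox{on }B_j .$$
Here and below the index $j$ on $\tau$ and $\gamma$ refers to $B_j$. It follows that for every $g\in W$ and every polynomial $w$ there is $g'\in W$ with
\begin{equation}\label{absorb}
\gamma_j(g')=\tau_j(w)\gamma_j(g)\quad\hbox{for all }j.
\end{equation}

Take the least $j$ such that $W\cap\Id(B_1)\cap\dots\cap\Id(B_j)\subseteq I$. Put $W'=W\cap\Id(B_1)\cap\dots\cap\Id(B_{j-1})$ and $I'=I+W'$. Then $I'\ne I$ and $I'\cap\Id(B_j)=I$. If $g\in W'$ in (\ref{absorb}), then $g'\in W'$. So $(I,I',B_j)$ is a trace layer.
\end{proof}

\begin{lemma}\label{finite}
Let $(I,I',B)$ be a trace layer over a field $F$ of characteristic zero, and let $Z(V)\subseteq\cO(V)$ be the unital algebra generated by all $\tau(w)$. Then $Z(V)$ is generated by the traces of words of bounded length, and $L(V)$ is a finitely generated $Z(V)$-module. The ideal of $Z(V)$ generated by the traces of words of length at least $2$ has finite codimension.
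\end{lemma}

\begin{proof}
Put $t=t(B)$ and $s=s(B)$. Let $Z_+$ be the part of positive degree in $Z(V)$, and $T=Z(V)\gamma(F\la V\ra)$. For $a\in\gamma(F\la V\ra)$ let $\chi_a$ be the characteristic polynomial of left multiplication by $a$ on $(B/J)\otimes\cO(V)$. By Newton's formulas its non-leading coefficients lie in $Z_+$. By the Cayley--Hamilton theorem, $(a\chi_a(a))^{s+1}=0$. Hence $T/Z_+T$ satisfies $a^{(t+1)(s+1)}=0$.

By the Nagata--Higman theorem there is $e$ such that $\gamma(w)\in Z_+T$ for all words $w$ of length at least $e$. For these words $\tau(w)\in Z_+^2$. Induction on the degree shows that the words of length less than $e$ generate $T$ as a $Z(V)$-module, and that their traces generate $Z(V)$. So $T$ is a Noetherian module, and it contains $L(V)$.

Finally, the $(t+1)$st elementary symmetric function of $t$ eigenvalues is zero. By Newton's formulas, $\tau(x_i)^{t+1}$ therefore lies in the ideal generated by the $\tau(x_i^j)$ with $j\ge2$. This gives the last assertion.
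\end{proof}

We now define the substitution complex, over any $\Lambda$. By a {\it functor} $M$ we mean here a quotient of two multigraded subfunctors of $V\mapsto\Lambda\la V\ra$ or of $V\mapsto E(V)$, both stable under all substitutions. Given $V$ with basis $(x_i)$, let $V_2$ and $V_2'$ be copies of $V^{\otimes2}$ with bases $(y_{ij})$ and $(y'_{ij})$. Let $V_3$ be a copy of $V^{\otimes3}$ with basis $(z_{ijl})$. Put
\begin{align*}
C_0M(V)&=M(V),\\
C_1M(V)&=M(V\oplus V_2)_{\deg_y=1},\\
C_2M(V)&=M(V\oplus V_3)_{\deg_z=1}\ \oplus\ M(V\oplus V_2\oplus V_2')_{\deg_y=\deg_{y'}=1}.
\end{align*}
Here $\deg_y$ is the total degree in all the $y_{ij}$, and similarly for $y'$ and $z$. Define $\partial_j\colon C_jM(V)\to C_{j-1}M(V)$ by
\begin{align*}
\partial_1c&=c\big|_{y_{ij}\mapsto x_ix_j},\\
\partial_2(f,g)&=f\big|_{z_{ijl}\mapsto y_{ij}x_l-x_iy_{jl}}
+g\big|_{y'_{ij}\mapsto x_ix_j}-g\big|_{y_{ij}\mapsto x_ix_j,\ y'_{ij}\mapsto y_{ij}},
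\end{align*}
where the last two substitutions are made simultaneously. Then $\partial_1\partial_2=0$. These formulas are modelled on the cobar resolution of an algebra with zero multiplication. We write $H_0M(V)$ for the cokernel of $\partial_1$ and $H_1M(V)$ for the middle homology.

Give $x_i$ the {\it weight} $1$, give $y_{ij}$ and $y'_{ij}$ the weight $2$, and give $z_{ijl}$ the weight $3$. The differentials preserve weights and are natural with respect to linear maps of $V$. A short exact sequence of functors yields a short exact sequence of complexes. An element of $C_1M(V)$ of weight $m$ has ordinary degree $m-1$. Consequently:

\medskip\noindent
$(*)$\quad {\it If $H_0M(V)$ vanishes in weights greater than $D$ for all $V$, then $M$ is spanned by substitution instances of its elements of degree at most $D$.}

\begin{lemma}\label{hom}
In the situation of Lemma \ref{finite}, each $C_jL(V)$ is a finitely generated $Z(V)$-module, and $H_0L(V)$ and $H_1L(V)$ are finite-dimensional over $F$.
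\end{lemma}

\begin{proof}
Apply Lemma \ref{finite} to $V\oplus V_2$, $V\oplus V_3$ and $V\oplus V_2\oplus V_2'$, and take the components of fixed degree in the additional variables. This gives the first assertion. The differentials are $Z(V)$-linear because the substitutions fix all $x_i$.

Let $w=x_ix_jw'$ be a word, where $w'$ may be empty. For $c\in C_0L(V)$ we have $\partial_1(\tau(y_{ij}w')c)=\tau(w)c$. For $c\in C_1L(V)$ with $\partial_1c=0$ we have
$$\partial_2\bigl(0,\ \tau(y'_{ij}w')\,c\bigr)=\tau(w)\,c-\tau(y_{ij}w')\,\partial_1c=\tau(w)\,c .$$
So $\tau(w)$ annihilates both homology modules. By Lemma \ref{finite}, they are finitely generated modules over a finite-dimensional algebra.
\end{proof}

\section{Polarization over a ring of coefficients}

In this section $\Lambda$ is a finitely generated commutative domain of characteristic zero and $F$ is its field of fractions. To {\it localize} means to replace $\Lambda$ by $\Lambda[1/a]$ for one non-zero $a$. All our constructions commute with this operation. After localizing, we assume that $\Lambda$ is regular. It then has finite global dimension.

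Fix $k\ge2$, put $U=\Lambda^k$, and let $G$ be the group scheme $GL_k$ over $\Lambda$. All $G$-modules are rational, and cohomology is Hochschild cohomology. Let $\Sigma(V)=\Sym(U^*\otimes V)$ be the coordinate ring of $\operatorname{Hom}(V,U)$. For a $G$-module $M$ put
$$M^\sharp(V)=(M\otimes\Sigma(V))^G .$$
This is the module of equivariant polynomial maps $\operatorname{Hom}(V,U)\to M$. Call $M$ {\it admissible} if $H^i(G,M\otimes\Sigma(V))=0$ for all $i>0$ and all $V$. Admissibility passes to direct summands and is preserved by localizing. The functor $\sharp$ is left exact, and it preserves any short exact sequence whose first term is admissible.

We need two published results.
\begin{enumerate}
\item[(HR)] \cite[Lemma 8.1]{HR}. Let $Z$ be a finitely generated commutative $\Lambda$-algebra and $\cO$ a finitely generated commutative $Z$-algebra. Let $E$ be a finitely generated $\cO$-module and $M\subseteq E$ a finitely generated $Z$-submodule. After localizing, $E/M$ is a free $\Lambda$-module.
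\item[(FK)] \cite[Theorem 33 and Proposition 28]{FK}; see also \cite[Sections 1, 2]{vdK}. Let $SL_k$ act rationally by automorphisms on a finitely generated commutative $\Lambda$-algebra $R$. Then, for some positive integer $N$, the algebra $R[1/N]$ has a good Grosshans filtration. Equivalently, $H^i(SL_k,R[1/N]\otimes\nabla(\lambda))=0$ for all $i>0$ and all dual Weyl modules $\nabla(\lambda)$.
\end{enumerate}

\begin{lemma}\label{adm}
(a) Let $Z$ be a finitely generated commutative $\Lambda$-algebra with an action of $G$, and $M$ a finitely generated $Z$-module with a compatible action. After localizing, $M$ is admissible.

(b) If a $G$-module $M$ is admissible and $\Lambda$-flat, then $M^\sharp(V)$ is $\Lambda$-flat for every $V$.
\end{lemma}

\begin{proof}
(a) Apply (FK) to the algebra $Z\oplus M$ in which $M^2=0$. After localizing, $H^i(SL_k,M\otimes\nabla(\lambda))=0$ for all $i>0$ and all $\lambda$. Every homogeneous component of $\Sigma(V)$ has a finite filtration by dual Weyl modules, by the characteristic-free Cauchy formula \cite{ABW}. These modules are $\Lambda$-free. So $M\otimes\Sigma(V)$ has no higher $SL_k$-cohomology, whatever $V$ is. Since $G/SL_k$ is a split torus, it has no higher $G$-cohomology either.

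(b) The Hochschild complex gives an infinite exact sequence $0\to M^\sharp(V)\to C^0\to C^1\to\cdots$ with flat terms $C^i=M\otimes\Sigma(V)\otimes\Lambda[G]^{\otimes i}$. As $\Lambda$ has finite global dimension, $M^\sharp(V)$ is flat.
\end{proof}

\begin{lemma}\label{weyl}
Let $P(V)$ be a finite direct sum of functors $V^{\otimes e}\otimes\Sym(V^{\oplus b})$ with $e+b\le k$. Let $P'_F$ be a subfunctor, with respect to linear maps, of the corresponding functor $P_F$ on $F$-spaces. Put $P'(V)=P(V)\cap P'_F(F\otimes V)$. Then for every $V$ the map
$$\iota\colon P'(V)\to P'(U)^\sharp(V),\qquad \iota(f)(\beta)=P(\beta)f\quad(\beta\colon V\to U),$$
is an isomorphism.
\end{lemma}

\begin{proof}
First consider $\Sym(V^{\oplus k})$, the ring of polynomials in the entries of a $k\times v$ matrix, where $v$ is the rank of $V$. The target of $\iota$ consists of the polynomials $\phi(\alpha,\beta)$ in a $k\times k$ matrix $\alpha$ and a $k\times v$ matrix $\beta$ such that $\phi(\alpha g,\beta)=\phi(\alpha,g\beta)$ for the generic invertible matrix $g$. The map $\iota$ sends $f$ to $f(\alpha\beta)$. Setting $\alpha=1$ shows that $\iota$ is injective. It also gives $\phi(g,\beta)=\phi(1,g\beta)$, so $\iota$ is surjective. Each $V^{\otimes e}\otimes\Sym(V^{\oplus b})$ is a sum of multihomogeneous components of $\Sym(V^{\oplus k})$ with respect to the $k$ copies of $V$. Hence $\iota$ is bijective for $P$, and likewise for $P_F$.

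Polynomial functors in characteristic zero are completely reducible, so $P_F=P'_F\oplus P''_F$ for a subfunctor $P''_F$. The injective map $\iota$ respects this decomposition. Thus an element $f\in P(V)$ belongs to $P'(V)$ if and only if all coefficients of the polynomial $\iota(f)\in P(U)\otimes\Sigma(V)$ belong to $P'_F(F\otimes U)$, that is, to $P'(U)$.
\end{proof}

For a $T$-ideal $I$ of $F\la X\ra$ put $I^\Lambda=I\cap\Lambda\la X\ra$. The following lemma is the main step. The localization and the number $D$ in it do not depend on $V$.

\begin{lemma}\label{key}
Let $B$ be a $\Lambda$-algebra with a finite basis and $(I,I',F\otimes B)$ a trace layer over $F$. Put $M=(I')^\Lambda/I^\Lambda$. After localizing, there is $D$ such that for all $V$
\begin{enumerate}
\item[(a)] the map $M(V)\to E(V)$ induced by $\gamma$ is injective and has a flat cokernel;
\item[(b)] $H_1M(V)$ vanishes in weights greater than $D$.
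\end{enumerate}
\end{lemma}

\begin{proof}
Write $L_F$ for the functor $\gamma(I')$ over $F$, and put $L(V)=E(V)\cap L_F(F\otimes V)$. Then $L$ is a multigraded subfunctor of $E$, and $\gamma$ embeds $M$ in $L$. We prove the assertions for $L$, and then show that $M=L$ after localizing. Let $b$ be the rank of $B$, and take $k=b+4$.

{\it Step 1: $k$ variables.} Localize so that $\tau(B)\subseteq\Lambda$. By Lemma \ref{finite}, there is $e$ such that $Z(F\otimes U)$ is generated by the traces of words of length less than $e$. Let $Z\subseteq\cO(U)$ be the $\Lambda$-algebra generated by these traces. It is finitely generated and $G$-stable, and the $C_jL(U)$ are $Z$-modules with compatible actions of $G$.

By Lemma \ref{hom}, $C_jL(U)$ has a finitely generated $Z$-submodule $Y_j$ with the same $F$-span. The module $C_jE(U)$ is finitely generated over $\cO(U)$. By (HR), after localizing, $C_jE(U)/Y_j$ is $\Lambda$-free for $j=0,1,2$. Its submodule $C_jL(U)/Y_j$ is torsion, and hence zero. So the $C_jL(U)$ are Noetherian $Z$-modules, and $E(U)/L(U)$ is $\Lambda$-free.

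By Lemma \ref{hom} there is $D\ge1$ such that $F\otimes H_jL(U)$ vanishes in weights greater than $D$ for $j=0,1$. The part of $H_jL(U)$ in these weights is a finitely generated $Z$-module that is torsion over $\Lambda$. We localize so that it is zero. Let $K_j$ be the kernel of $\partial_j$ on $C_jL(U)$. In weights greater than $D$ we now have exact sequences of $G$-modules
\begin{equation}\label{two}
\begin{gathered}
0\to K_1\to C_1L(U)\to C_0L(U)\to0,\\
0\to K_2\to C_2L(U)\to K_1\to0 .
\end{gathered}
\end{equation}
By Lemma \ref{adm}(a), after localizing again, the $Z$-modules $K_1$, $K_2$, $L(U)$ and the $\cO(U)$-module $E(U)$ are admissible. By the long exact cohomology sequence, $E(U)/L(U)$ is admissible too.

{\it Step 2: any number of variables.} As a functor of $V$, each $C_jE(V)$ is a finite direct sum of functors $V^{\otimes i}\otimes\Sym(V^{\oplus b})$ with $i\le4$. For example,
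$$C_1E(V)=B\otimes B^*\otimes V^{\otimes2}\otimes\cO(V).$$
Its subfunctor $C_jL(V)$ is of the kind considered in Lemma \ref{weyl}. Hence $\iota$ identifies $C_jL(V)$ with $(C_jL(U))^\sharp(V)$. This identification preserves weights. It also commutes with the differentials, because they are natural in $V$.

The weight components of $K_1$ and $K_2$ are direct summands, so they are admissible. Therefore the sequences (\ref{two}) remain exact when we apply $\sharp$. This means that $H_0L(V)$ and $H_1L(V)$ vanish in weights greater than $D$, for every $V$. In the same way
$$E(V)/L(V)\cong(E(U)/L(U))^\sharp(V),$$
and this module is flat by Lemma \ref{adm}(b).

{\it Step 3: $M=L$.} The part of $L(\Lambda^D)/M(\Lambda^D)$ of degree at most $D$ is a finitely generated torsion $\Lambda$-module. Localize so that it is zero. A multihomogeneous element of degree at most $D$ involves at most $D$ variables. So $M$ contains all elements of $L$ of degree at most $D$, in any number of variables. By Step 2 and $(*)$, $M=L$.
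\end{proof}

\section{Proofs of the theorems}

Both theorems follow from one statement on specialization.

\begin{lemma}\label{spec}
Let $\Lambda_0\subseteq\Omega$ be a finitely generated subring, $A$ a $\Lambda_0$-algebra with a finite basis, and $f_1,\dots,f_m$ a multilinear basis of identities of $A_\Omega$. There is a finitely generated ring $\Lambda$, with $\Lambda_0\subseteq\Lambda\subseteq\Omega$ and $f_j\in\Lambda\la X\ra$, such that for every homomorphism from $\Lambda$ to an infinite field $K$
\begin{enumerate}
\item[(a)] the images of $f_1,\dots,f_m$ form a basis of identities of $A_K=K\otimes_{\Lambda_0}A$;
\item[(b)] corresponding multihomogeneous components of $K\la X\ra/\Id(A_K)$ and $\Omega\la X\ra/\Id(A_\Omega)$ have equal dimensions.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $I_0\subset\dots\subset I_r$ and $B_1,\dots,B_r$ from Lemma \ref{filt}, applied to $A_\Omega$. By Lemma \ref{section}, there are finite-dimensional algebras $A_i$ and $C_i$, with $C_i$ commutative, and algebra homomorphisms
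\begin{equation}\label{sec}
B_i\twoheadleftarrow A_i\hookrightarrow A_\Omega\otimes C_i .
\end{equation}
Choose bases of $A_i$, $B_i$ and $C_i$. Let $\Lambda$ be generated over $\Lambda_0$ by
\begin{itemize}
\item the structure constants of these algebras;
\item the matrix entries of the maps (\ref{sec}) and of one-sided linear inverses to them;
\item the coefficients of the $f_j$ and of finite multilinear generating sets of the $I_i$.
\end{itemize}
From now on $A_i$, $B_i$ and $C_i$ denote the $\Lambda$-spans of the chosen bases. The maps (\ref{sec}) remain surjective and injective, respectively, after any base change $\Lambda\to K$. If $K$ is an infinite field, then tensoring with a commutative $K$-algebra preserves identities. Hence
\begin{equation}\label{incl}
\Id(A_K)\subseteq\Id(K\otimes_\Lambda B_i)\qquad(i=1,\dots,r).
\end{equation}

The ideals $I_i$ are defined over the field of fractions $F$ of $\Lambda$. The conditions defining a trace layer are linear, and the radical commutes with field extensions in characteristic zero. So we have trace layers over $F$. Localize so that Lemma \ref{key} holds for all of them with a common $D\ge1$. Put $M_i=I_i^\Lambda/I_{i-1}^\Lambda$ and $R=\Lambda\la X\ra/I_0^\Lambda$. Let $E_i$ be the functor $E$ associated with $B_i$.

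We first show that $I_0^\Lambda$ is finitely generated. The functor $R$ has a finite filtration with factors $M_i$. By Lemma \ref{key}(b) and the homology exact sequence, $H_1R(V)$ vanishes in weights greater than $D$. Now consider the exact sequence
$$H_1R(V)\to H_0I_0^\Lambda(V)\to H_0\Lambda\la V\ra .$$
Its last term vanishes in weights greater than $1$, since $x_ix_jw=\partial_1(y_{ij}w)$. So the middle term vanishes in weights greater than $D$, for every $V$. By $(*)$, the $T$-ideal $I_0^\Lambda$ is generated by its elements of degree at most $D$ in $x_1,\dots,x_D$. These form a finitely generated $\Lambda$-module. Each generator of this module is an $F$-linear combination of polynomials
\begin{equation}\label{cons}
u\,f_j(w_1,\dots,w_l)\,v,
\end{equation}
where $u$, $v$ and the $w_i$ are words, and $u$, $v$ may be empty. We localize once more, inverting the denominators in these combinations. Then $I_0^\Lambda$ is the $\Lambda$-span of the polynomials (\ref{cons}).

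Now fix a homomorphism $\Lambda\to K$ to an infinite field. By Lemma \ref{key}(a), the modules $M_i(V)$ are flat, and the maps
\begin{equation}\label{inj}
K\otimes M_i(V)\to K\otimes E_i(V)
\end{equation}
are injective. By flatness, the spaces $K\otimes I_i^\Lambda$ form a chain of subspaces of $K\la X\ra$ with factors $K\otimes M_i$. Its first term is the $T$-ideal generated by the images of the $f_j$. It lies in $\Id(A_K)$, because the $f_j$ are multilinear and vanish on a basis of $A$.

Suppose that $f\in\Id(A_K)$ is not in $K\otimes I_0^\Lambda$. Then $f$ represents a non-zero element of $K\otimes M_i(V)$ for some $i$ and $V$. By (\ref{inj}), its generic evaluation in $K\otimes B_i$ is non-zero. This contradicts (\ref{incl}), and (a) is proved.

Thus $K\la X\ra/\Id(A_K)=K\otimes R$. Each multihomogeneous component of $R$ is a finitely generated flat module over the Noetherian domain $\Lambda$. So it is projective of constant rank, which gives (b).
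\end{proof}

We will use two standard remarks. First, let $K$ be infinite with algebraic closure $\bar K$. Then $\Id(A_{\bar K})=\bar K\otimes\Id(A_K)$. A $T$-ideal generated by multilinear polynomials is spanned by elements of the form (\ref{cons}), so its formation also commutes with field extension. It therefore suffices to prove the theorems for algebraically closed $K$. Second, for $\Lambda_0\subseteq\Lambda$ as in Lemma \ref{spec}, there is a non-zero $a\in\Lambda_0$ such that every homomorphism from $\Lambda_0$ to an algebraically closed field that does not annihilate $a$ extends to $\Lambda$ \cite[Proposition 5.23]{AM}.

\medskip

{\it Proof of Theorem \ref{main}.} Let $\Theta$ be the commutative ring generated by $d^3$ structure constants subject to the associativity equations. It carries a universal algebra of rank $d$. Every $d$-dimensional $K$-algebra is obtained from it through a homomorphism $\Theta\to K$.

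Call a prime ideal $\mathfrak p$ of $\Theta$ {\it tame} if there are $N$ and $D$ such that the conclusion of the theorem holds for all algebras given by homomorphisms $\Theta/\mathfrak p\to K$, with $K$ algebraically closed and $N\ne0$ in $K$. The Noetherian ring $\Theta$ has finitely many minimal primes. So it suffices to prove that every prime is tame.

If not, let $\mathfrak p$ be maximal among the primes that are not tame, and put $\Lambda_0=\Theta/\mathfrak p$. If $\Lambda_0$ had characteristic $p>0$, the condition would hold vacuously with $N=p$. So $\Lambda_0$ has characteristic zero. Let $\Omega$ be the algebraic closure of its field of fractions. Apply Lemma \ref{spec} to the universal algebra over $\Lambda_0$, and choose $a\in\Lambda_0$ as in the second remark. For the homomorphisms $\Lambda_0\to K$ that do not annihilate $a$, the conclusion holds with $D=\max\deg f_j$. Any other homomorphism annihilates one of the finitely many primes of $\Lambda_0$ minimal over $a$. These correspond to primes of $\Theta$ strictly containing $\mathfrak p$, which are tame. Taking the product of their numbers $N$ and the maximum of all the numbers $D$, we see that $\mathfrak p$ is tame. This is a contradiction. \qed

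\medskip

{\it Proof of Theorem \ref{red}.} Apply Lemma \ref{spec} with $\Lambda_0=\ZZ$ and $\Omega=\bar\QQ$, and put $N=|a|$, where $a$ is as in the second remark. \qed

\medskip

{\it Proof of Corollary \ref{tors}.} The space $\QQ I$ is a $T$-ideal of $\QQ\la X\ra$, and it is generated by finitely many multilinear $f_j\in I$. Let $I^\circ\subseteq I$ be the $T$-ideal of $\ZZ\la X\ra$ that they generate. By (K2), $\bar\QQ I=\Id(A_{\bar\QQ})$ for an algebra $A$ with a finite basis over a finitely generated subring of $\bar\QQ$.

The ring $\Lambda$ given by Lemma \ref{spec} has a homomorphism to $\bar{\mathbb F}_p$ for almost all $p$. Let $p$ be such a prime, and let $Y$ be a multihomogeneous component of $\ZZ\la X\ra/I^\circ$. It is a finitely generated abelian group, and by the lemma $\dim Y/pY=\dim\QQ\otimes Y$. So $Y$ has no $p$-torsion. Since $\QQ I^\circ=\QQ I$, the torsion subgroup of $\ZZ\la X\ra/I$ is a quotient of that of $\ZZ\la X\ra/I^\circ$. Hence it has no $p$-torsion either. \qed

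\medskip

Products of $T$-ideals give some information in the remaining characteristics. They show that, for a fixed infinite field $K$, the $n$ for which $M_n(K)$ is finitely based form an initial segment of the positive integers. By Theorem \ref{main}, the length of this segment tends to infinity with the characteristic. In the terminology of \cite{O}, the next proposition computes a separator.

\begin{proposition}
Let $K$ be an infinite field and $T_n=\Id(M_n(K))$. The only $T$-ideal $I\subseteq T_n$ with $T_{n+1}\subseteq T_1I$ is $T_n$. Consequently, if $T_{n+1}$ is finitely generated, then so is $T_n$.
\end{proposition}

\begin{proof}
By Lewin's theorem, $T_1T_n$ is the ideal of identities of the block triangular matrices with diagonal blocks of sizes $1$ and $n$ \cite[Section 1.9]{GZ}. So $T_{n+1}\subseteq T_1T_n$.

Let $f(x_1,\dots,x_r)\in T_n$. Take new variables $x,y$ and a central indeterminate $t$. Write
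$$(t-x)\,f\bigl(x_1(t-x),\dots,x_r(t-x)\bigr)=\sum t^jg_j,\qquad g=\sum x^jy\,g_j .$$
Evaluate $g$ in $M_{n+1}(\bar K)$, and let $v$ be a non-zero row vector with $vx=\lambda v$. The singular matrix $\lambda-x$ is a product $ab$ of matrices of sizes $(n+1)\times n$ and $n\times(n+1)$. Hence $vg=vy\,a\,f(bx_1a,\dots,bx_ra)\,b=0$. Diagonalizable matrices $x$ are Zariski dense, so $g\in T_{n+1}$.

Suppose that $I\subseteq T_n$ and $T_{n+1}\subseteq T_1I$, and put $R=K\la X\ra/I$. The triangular algebra $\left(\begin{smallmatrix}K&R^+\\0&R\end{smallmatrix}\right)$ satisfies the identities in $T_1I$, so it satisfies $g=0$. Substitute $x=e_{11}$, $y=e_{12}$, and the free generators of $R$ in the lower right corner for the $x_i$. The upper right entry of the value is $f+I$. Thus $f\in I$, and $I=T_n$.

Finally, if $T_{n+1}$ is finitely generated, then the inclusion $T_{n+1}\subseteq T_1T_n$ gives $T_{n+1}\subseteq T_1I$ for a finitely generated $T$-ideal $I\subseteq T_n$.
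\end{proof}

\begin{rk}
The proof gives no explicit values for $N$ and $D$, since it uses Noetherian arguments several times. Theorems \ref{main} and \ref{red} say nothing about the finitely many excluded primes. Some primes must be excluded in Theorem \ref{red}(b), by \cite{Sc}. We do not know whether, for $M_n$, it is enough to assume $p>n$.
\end{rk}

\begin{thebibliography}{99}

\bibitem{ABW} K. Akin, D. A. Buchsbaum, J. Weyman, Schur functors and Schur complexes, Adv. Math. 44 (1982), 207--278.

\bibitem{AGPR} E. Aljadeff, A. Giambruno, C. Procesi, A. Regev, Rings with Polynomial Identities and Finite Dimensional Representations of Algebras, AMS Colloquium Publications 66, 2020.

\bibitem{AKK} E. Aljadeff, A. Kanel-Belov, Y. Karasik, Kemer's theorem for affine PI algebras over a field of characteristic zero, J. Pure Appl. Algebra 220 (2016), 2771--2808.

\bibitem{ADKT} T. Asparouhov, V. Drensky, P. Koev, D. Tsiganchev, Generic $2\times2$ matrices in positive characteristic, J. Algebra 225 (2000), 451--486.

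\bibitem{AM} M. F. Atiyah, I. G. Macdonald, Introduction to Commutative Algebra, Addison-Wesley, 1969.

\bibitem{BMD} Yu. Bahturin, D. Martinez Correa, D. Diniz, Finite basis property for finite graded algebras, arXiv:2606.17206.

\bibitem{Be1} A. Ya. Belov, On the rationality of Hilbert series of relatively free algebras, Russian Math. Surveys 52 (1997), 394--395.

\bibitem{Be2} A. Ya. Belov, On non-Specht varieties, Fundam. Prikl. Mat. 5 (1999), 47--66.

\bibitem{Be3} A. Ya. Belov, The local finite basis property and local representability of varieties of associative rings, Izv. Math. 74 (2010), 1--126.

\bibitem{DM} H. Derksen, V. Makam, Weyl's polarization theorem in positive characteristic, arXiv:1803.03602.

\bibitem{Dr} V. Drensky, Finite basis problem for varieties of algebraic systems, arXiv:2602.18805.

\bibitem{Fo} E. Formanek, Central polynomials for matrix rings, J. Algebra 23 (1972), 129--132.

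\bibitem{FK} V. Franjou, W. van der Kallen, Power reductivity over an arbitrary base, Doc. Math., Extra Volume Suslin (2010), 171--195.

\bibitem{GZ} A. Giambruno, M. Zaicev, Polynomial Identities and Asymptotic Methods, AMS Mathematical Surveys and Monographs 122, 2005.

\bibitem{Gr} A. V. Grishin, Examples of $T$-spaces and $T$-ideals of characteristic 2 without the finite basis property, Fundam. Prikl. Mat. 5 (1999), 101--118.

\bibitem{HR} M. Hochster, J. L. Roberts, Rings of invariants of reductive groups acting on regular rings are Cohen--Macaulay, Adv. Math. 13 (1974), 115--175.

\bibitem{vdK} W. van der Kallen, Good Grosshans filtration in a family, arXiv:1109.5822.

\bibitem{Ke1} A. R. Kemer, Ideals of Identities of Associative Algebras, AMS Translations of Mathematical Monographs 87, 1991.

\bibitem{Ke2} A. R. Kemer, Identities of finitely generated algebras over an infinite field, Math. USSR-Izv. 37 (1991), 69--96.

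\bibitem{KA} A. Kemer, I. Averyanov, Conjecture of Procesi for 2-generated algebra of generic $3\times3$ matrices, J. Algebra 299 (2006), 151--170.

\bibitem{Ko} P. Koshlukov, Basis of the identities of the matrix algebra of order two over a field of characteristic $p\ne2$, J. Algebra 241 (2001), 410--434.

\bibitem{Kr} R. L. Kruse, Identities satisfied by a finite ring, J. Algebra 26 (1973), 298--318.

\bibitem{Lv} I. V. L'vov, Varieties of associative rings I, Algebra i Logika 12 (1973), 269--297.

\bibitem{O} A. Yu. Olshanskii, On products of $T$-ideals in free algebras and free group algebras, arXiv:0706.0590.

\bibitem{P1} C. Procesi, Rings with Polynomial Identities, Marcel Dekker, 1973.

\bibitem{P2} C. Procesi, The geometry of polynomial identities, arXiv:1502.00764.

\bibitem{Sc} W. F. Schelter, On a question concerning generic matrices over the integers, J. Algebra 96 (1985), 48--53.

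\bibitem{Sh} V. V. Shchigolev, Examples of infinitely based $T$-ideals, Fundam. Prikl. Mat. 5 (1999), 307--312.

\end{thebibliography}

\end{document}
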